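\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Absolute continuity in the vanishing discount limit of perpetuities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider independent identically distributed pairs $(\xi_k,\eta_k)$ in $\R\times\R^d$ with $\E\xi_1=0$. As $b\to1-$, the normalized distribution of the discounted perpetuity $\sum_{k\geq0}b^ke^{-\xi_1-\ldots-\xi_k}\eta_{k+1}$ converges on bounded sets to the invariant Radon measure of the critical random difference equation. Under the usual logarithmic moment condition on $\eta_1$ we prove that this measure is absolutely continuous whenever $\xi_1$ has a finite moment of order greater than three and no hyperplane is invariant. No smoothness or arithmetic assumption is made, so that all nondegenerate finitely supported distributions are covered. The exponent three cannot be lowered.
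\end{abstract}

\noindent Key words: absolute continuity; critical random difference equation; invariant measure; perpetuity; random walk conditioned to stay positive

\noindent 2020 Mathematics Subject Classification: Primary: 60G30, 60H25; Secondary: 28A80, 60G50

\section{Introduction}

Fix $d\in\N$ and a random pair $(\xi,\eta)$ with values in $\R\times\R^d$. The dependence between $\xi$ and $\eta$ is unrestricted. Given independent pairs $(\xi_k,\eta_k)$, $k\in\N$, with this distribution, put $S_0:=0$, $S_k:=\xi_1+\ldots+\xi_k$ and
$$\psi_k(x):=e^{-\xi_k}x+\eta_k,\quad x\in\R^d.$$
If $\eta_k$ is read as a payment and $e^{-\xi_k}$ as a discount factor, then $\sum_{k\geq0}e^{-S_k}\eta_{k+1}$ is the present value of an infinite stream of payments, a {\it perpetuity}. In the critical case $\E\xi=0$ this series diverges, apart from degenerate situations. Any additional discount $b\in(0,1)$ restores convergence and produces the {\it discounted perpetuity}
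$$Y_b:=\sum_{k\geq0}b^ke^{-S_k}\eta_{k+1}.$$

The papers \cite{INS} and \cite{IMN} describe how perpetuities grow when the discount vanishes. We study the fine structure of the distribution instead, and ask whether it has a density. For convergent perpetuities with discrete $(\xi,\eta)$ this is a long-standing open problem. It contains the problem of Bernoulli convolutions, and the answer is known to depend on the arithmetic of the parameters. We shall show that at the endpoint $b=1$ arithmetic plays no role.

Our standing assumptions are
\begin{equation}\label{A1}
\E\xi=0,\quad \PP\{\xi=0\}<1,\quad \E(|\xi|+\log^+|\eta|)^{2+\delta}<\infty~~\text{for some }\delta>0,
\end{equation}
where $|\cdot|$ is the maximum norm, and
\begin{equation}\label{A2}
\PP\{\langle v,\eta\rangle=c(1-e^{-\xi})\}<1\quad\text{for all }v\in\R^d\setminus\{0\}\text{ and }c\in\R.
\end{equation}
Condition \eqref{A2} says that no affine hyperplane is almost surely (a.s.) invariant under $\psi_1$. Under these assumptions the Markov chain $X_n=\psi_n(X_{n-1})$ has no stationary distribution. However, there is a nonzero Radon measure $\nu$, unique up to a constant factor, which is {\it invariant} in the sense that $\nu(B)=\E\nu(\psi_1^{-1}(B))$ for all Borel sets $B$; see Proposition \ref{bbe} below.

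Here is our main result.

\begin{thm}\label{main1}
Assume \eqref{A1}, \eqref{A2} and that $\E|\xi|^p<\infty$ for some $p>3$. Then $\nu$ is absolutely continuous with respect to Lebesgue measure. If $d=1$, then $\nu$ is equivalent to Lebesgue measure on $\R$ or on a half-line.
\end{thm}

\begin{rem}
Condition \eqref{A2} is necessary, for an invariant hyperplane would carry $\nu$. The moment conditions are automatic for finitely supported $(\xi,\eta)$. For instance, the theorem applies to the maps $x\mapsto rx+1$ and $x\mapsto x/r+1$, chosen with equal probabilities, for every real $r>1$. Integers, Pisot numbers and Liouville numbers are no exception.
\end{rem}

The existence of $\nu$ only requires slightly more than two moments. The next result shows that for absolute continuity the threshold is three.

\begin{thm}\label{main2}
Let $d=1$, $\eta=1$ and $\xi=\upsilon\log2$, where $\upsilon$ is a centered random variable with values in $\{-1,0,1,2,\ldots\}$ such that $x^3\PP\{\upsilon>x\}$ is bounded away from $0$ and $\infty$ on $[1,\infty)$. Then \eqref{A1} and \eqref{A2} hold, $\E|\xi|^p<\infty$ for all $p<3$, and $\nu$ is singular.
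\end{thm}

The density of $\nu$ governs the discounted perpetuities on bounded sets.

\begin{thm}\label{main3}
Under the assumptions of Theorem \ref{main1}, let $f$ be the density of $\nu$. If $B_1$ and $B_2$ are bounded Borel sets with boundaries of Lebesgue measure zero and $\nu(B_2)>0$, then
$$\lim_{b\to1-}\frac{\PP\{Y_b\in B_1\}}{\PP\{Y_b\in B_2\}}=\frac{\int_{B_1}f(x){\rm d}x}{\int_{B_2}f(x){\rm d}x}.$$
\end{thm}

Finally, let $(\hat S_k)_{k\geq0}$ be the walk $(S_k)$ conditioned to stay positive, as constructed in Section \ref{sec:rev}. Theorem \ref{main1} with $\eta=1$ has the following consequence, which includes lattice walks.

\begin{cor}\label{cor}
If $\xi$ is centered, nondegenerate and has a finite moment of order greater than three, then $\sum_{k\geq0}e^{-\hat S_k}$ has an absolutely continuous distribution.
\end{cor}

We do not decide the borderline case $p=3$ of Theorem \ref{main1}, and we make no claim about the type of the distribution of $Y_b$ for a fixed $b<1$.

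\section{Related literature}

\noindent {\sc Discounted perpetuities}. A strong law, a functional central limit theorem and a law of the iterated logarithm for $\sum_{k\geq0}b^{S_k}\eta_{k+1}$ with $\E\xi>0$ are proved in \cite{INS}. The model $Y_b$ is that of \cite{IMN}, where functional limit theorems for $\log Y_b$ are obtained. These results concern scales which grow as $b\to1-$. Series like the one in Corollary \ref{cor} arise for critical branching processes in random environment \cite{AGKV}.

\medskip
\noindent {\sc Absolute continuity in the convergent case}. A nondegenerate perpetuity is either absolutely continuous or continuous singular \cite{Grin}, and no general criterion is known.

\noindent {\it Random power series}. The distribution of $\sum_{k\geq0}\pm b^k$, $b\in(1/2,1)$, is singular if $1/b$ is a Pisot number \cite{Erdos39} or a quartic Salem number \cite{OpenAI}. It is absolutely continuous for almost every $b$ \cite{Solomyak}, even outside a set of dimension zero \cite{Shmerkin}, and for algebraic $b$ close to $1$ in terms of the Mahler measure \cite{Varju}.

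\noindent {\it Random discount factors}. Absolute continuity for almost all contraction ratios in the appropriate region is proved in \cite{SSS}. Explicit examples, including some which contract only on average, are given in \cite{KK1}; they rest on separation estimates available for algebraic parameters. Higher integrability of self-similar densities is established in \cite{KK2}.

All these sufficient conditions for absolute continuity require $\E\xi>0$, and they either exclude a set of parameters or impose an arithmetic hypothesis.

\medskip
\noindent {\sc The critical case}. The measure $\nu$ was constructed by Babillot, Bougerol and Elie \cite{BBE}. For uniqueness see also \cite{Brofferio}, and for an account of the construction see \cite{BBD}. We state what we need from these papers. Let $L_0:=0$ and $L_k:=\inf\{n>L_{k-1}:S_n>S_{L_{k-1}}\}$ be the strict ascending ladder epochs, and put $\Psi_k:=\psi_{L_k}\circ\ldots\circ\psi_{L_{k-1}+1}$.

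\begin{prop}\label{bbe}
Assume \eqref{A1} and that $\PP\{\psi_1(x)=x\}<1$ for all $x\in\R^d$. Then the limit $Z:=\lim_{k\to\infty}\Psi_1\circ\ldots\circ\Psi_k(x)$ exists a.s.\ and does not depend on $x$. If $\rho$ is the distribution of $Z$, then
\begin{equation}\label{nu}
\nu(B):=\E\sum_{n=0}^{L_1-1}\rho\big(\{x:\psi_n\circ\ldots\circ\psi_1(x)\in B\}\big)
\end{equation}
defines an infinite invariant Radon measure, and every invariant Radon measure is a multiple of $\nu$.
\end{prop}

The term $n=0$ in \eqref{nu} shows that $\rho\leq\nu$. Hence $\nu$ is absolutely continuous if, and only if, $\rho$ is.

Later work determined the behavior of $\nu$ at infinity, where for $d=1$ it resembles ${\rm d}x/|x|$; see \cite{BBD} and \cite{BB}. That is a statement about large sets, which leaves the type of $\nu$ undecided. Absolute continuity is immediate if $\eta$ has a conditional density given $\xi$. We are not aware of an earlier general result for discrete $(\xi,\eta)$.

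\medskip
\noindent {\sc Sources of the method}. Lemma \ref{dual} is Tanaka's time reversal \cite{Tanaka}. Extracting independent signs by permuting maps with a prescribed total slope is a known device, see for example \cite{SSS}. Lemma \ref{fourier} is a counting argument of Erd\H{o}s--Kahane type, see \cite{PSS}. Proving absolute continuity through the overlap of two independent random sets is familiar from random coin tossing \cite{HK, LPP}. Our random sets are close relatives of the cutpoints studied in \cite{CFR}. The last part of Theorem \ref{main1} is in the spirit of \cite{MS}. The main new steps are Lemma \ref{levels} and Proposition \ref{overlap}.

\section{Proof of Theorem \ref{main1}}

After a time reversal, $Z$ becomes a series driven by the conditioned walk. This walk typically spends a time of order $m$ near height $m$. The many terms of size $e^{-m}$ then smooth the distribution of $Z$ at that scale. The obstacle is that, with probability of order $1/m$, the walk passes height $m$ almost without return, and these probabilities are not summable. We show that two independent walks have too few such heights in common for the defect to survive averaging.

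In this section $q:=p-3>0$. The letter $C$ denotes positive constants which depend only on the distribution of $(\xi,\eta)$ and may change from line to line.

\subsection{Time reversal}\label{sec:rev}

Call $\{L_{k-1}+1,\ldots,L_k\}$ the $k$th {\it block}, and put $H_k:=S_{L_k}-S_{L_{k-1}}$ and $H:=H_1$. For a sequence $(a_j)_{j\in\N}$, let $(\hat a_j)$ be the sequence obtained by reversing every block:
$$\hat a_j:=a_{L_k+L_{k-1}+1-j},\quad L_{k-1}<j\leq L_k.$$
Put $\hat S_0:=0$ and $\hat S_j:=\hat\xi_1+\ldots+\hat\xi_j$. Then
\begin{equation}\label{blocks}
\hat S_j\geq\hat S_{L_k}=S_{L_k}>\hat S_{L_{k-1}},\quad L_{k-1}<j\leq L_k.
\end{equation}
In particular $\hat S_j\to\infty$ a.s. Since $\Psi_k=\hat\psi_{L_{k-1}+1}\circ\ldots\circ\hat\psi_{L_k}$, we have
\begin{equation}\label{Z}
Z=\lim_{k\to\infty}\sum_{j=0}^{L_k-1}e^{-\hat S_j}\hat\eta_{j+1}\quad\text{a.s.}
\end{equation}

Let $U$ be the renewal measure of the weak descending ladder heights. Reversing the first $n$ steps gives the second equality in
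\begin{equation}\label{U}
U(\cdot)=\sum_{n\geq0}\PP\Big\{S_n=\min_{j\leq n}S_j,\ -S_n\in\cdot\Big\}=\sum_{n\geq0}\PP\{n<L_1,\ -S_n\in\cdot\}.
\end{equation}
Consequently,
\begin{equation}\label{H}
\PP\{H>x\}=\int_{[0,\infty)}\PP\{\xi>x+y\}U({\rm d}y),\quad x\geq0.
\end{equation}
A renewal measure is uniformly bounded on unit intervals. Therefore $\E H^{p-1}<\infty$, and $h(x):=U([0,x))\leq C(1+x)$ for $x>0$. Put $\tau:=\inf\{n\geq1:S_n\leq0\}$.

\begin{lemma}\label{dual}
Let $\omega_1,\omega_2,\ldots$ be independent identically distributed random vectors such that $\xi_k$ is a component of $\omega_k$. For $n\in\N$ and measurable $F\geq0$,
$$\E F(\hat\omega_1,\ldots,\hat\omega_n)=\E\big[F(\omega_1,\ldots,\omega_n)h(S_n);\,\tau>n\big].$$
\end{lemma}

\begin{proof}
The blocks are independent and identically distributed, so we may reverse the order of the first $k$ of them. Thus, on the event that $m$ is a ladder epoch, $(\hat\omega_1,\ldots,\hat\omega_m)$ has the same distribution as $(\omega_m,\ldots,\omega_1)$. Reversal of the first $m$ steps turns this event into $\{\tau>m\}$. Hence
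$$\E[G(\hat\omega_1,\ldots,\hat\omega_m);\,m\text{ is a ladder epoch}]=\E[G(\omega_1,\ldots,\omega_m);\,\tau>m]$$
for measurable $G\geq0$. By \eqref{blocks}, a ladder epoch $m\geq n$ is the first one in $[n,\infty)$ exactly when $\hat S_m=\min_{n\leq j\leq m}\hat S_j$. Summing over $m$ yields
$$\E F(\hat\omega_1,\ldots,\hat\omega_n)=\sum_{m\geq n}\E\Big[F(\omega_1,\ldots,\omega_n);\,\tau>n,\ S_m=\min_{n\leq j\leq m}S_j>0\Big].$$
The Markov property at time $n$ completes the proof.
\end{proof}

For $x\geq0$ put
$$T(x):=\inf\{n\geq0:S_n>x\},\qquad \Delta(x):=S_{T(x)}-\max_{j<T(x)}S_j,$$
and define $\hat T(x)$ and $\hat\Delta(x)$ in the same way from $(\hat S_j)$. By summation over $n$, Lemma \ref{dual} remains true with $\hat T(x)$ and $T(x)$ in place of $n$.

The variable $\Delta(x)$ is the ladder increment which straddles $x$. It dominates the overshoot $S_{T(x)}-x$. Since $\sum_k\PP\{x-y<S_{L_k}\leq x\}\leq C(1+y)$, we have $\E\phi(\Delta(x))\leq C\E(1+H)\phi(H)$ for measurable $\phi\geq0$. As $\E H^{2+q}<\infty$, this gives
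\begin{equation}\label{over}
\E\Delta(x)\leq C,\qquad \E[1+\Delta(x);\,\Delta(x)>g]\leq Cg^{-q},\qquad x\geq0,\ g\geq1.
\end{equation}
The same bounds hold for the walk $(-S_n)$.

Let $0\leq y\leq r$, $r>0$, and $\sigma:=\inf\{n\geq1:y+S_n\notin(0,r]\}$. Wald's identity gives $\E(y+S_\sigma)=y$, while $\E(y+S_\sigma)^-\leq C$ by \eqref{over} for $(-S_n)$. Hence
\begin{equation}\label{ruin}
\PP\{y+S_\sigma>r\}\leq C(1+y)/r;\quad\text{in particular,}\quad\PP\{T(r)<\tau\}\leq C/r.
\end{equation}

\subsection{Random signs}

The difference of the maps $\psi_1\circ\psi_2$ and $\psi_2\circ\psi_1$ is the constant vector
$$\chi:=(1-e^{-\xi_2})\eta_1-(1-e^{-\xi_1})\eta_2.$$
Suppose that $\langle v,\chi\rangle=0$ a.s.\ for some $v\neq0$. Fixing a typical value of $(\xi_2,\eta_2)$ with $\xi_2\neq0$ then contradicts \eqref{A2}. Thus $\chi$ is not concentrated on a proper linear subspace, and $d$ independent copies of $\chi$ are linearly independent with positive probability.

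Split $\psi_1,\ldots,\psi_{2d}$ into $d$ consecutive pairs. Let independent symmetric signs $s_1,\ldots,s_d$ decide the order within each pair, and compose all the maps. The result is distributed like $\psi_1\circ\ldots\circ\psi_{2d}$. Its slope does not depend on the signs. Its translation part has the form $\beta+\sum_{l\leq d}s_l\zeta_l$, where $\beta$ and the $\zeta_l$ do not depend on the signs, and $\zeta_l$ is a positive multiple of the $l$th copy of $\chi$.

The new random map satisfies our moment assumptions, has no a.s.\ fixed point, and leaves $\nu$ invariant. By the uniqueness in Proposition \ref{bbe}, it suffices to prove absolute continuity for the new map. So, until the end of Section \ref{sec:ac}, we assume that
$$\eta_k=\beta_k+\sum_{l=1}^ds_{k,l}\zeta_{k,l}.$$
Here the $s_{k,l}$ are independent symmetric signs, independent of the independent identically distributed vectors $\omega_k:=(\xi_k,\beta_k,\zeta_{k,1},\ldots,\zeta_{k,d})$. Moreover, there is $\kappa\geq1$ such that, with positive probability,
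\begin{equation}\label{active}
\kappa^{-1}|t|\leq\max_{l\leq d}|\langle t,\zeta_{k,l}\rangle|\leq\kappa|t|\quad\text{for all }t\in\R^d.
\end{equation}
Call $\omega_k$ {\it active} if \eqref{active} holds, and call $\hat\omega:=(\hat\omega_j)_{j\in\N}$ the {\it environment}. The reversed signs $\hat s_{j,l}$ are again independent, symmetric and independent of $\hat\omega$.

By \eqref{over} there is $\theta>1$ such that $\PP\{S_{T(x)}-x\leq\log\theta\}\geq1/2$ for all $x\geq0$. We divide $\xi$ by $\log\theta$ and keep the notation. Then $\theta^{-\hat S_j}$ replaces $e^{-\hat S_j}$ in \eqref{Z}, and
\begin{equation}\label{unit}
\PP\{S_{T(x)}\leq x+1\}\geq1/2,\quad x\geq0.
\end{equation}

\subsection{Levels which are seldom hit}

For $m\in\N$, we say that the walk {\it hits level $m$ at time $j$} if $S_j\in(m,m+1]$ and $\omega_{j+1}$ is active. Let $N_m$ be the total number of hits of level $m$ by the reversed walk, that is, the number of $j$ with $\hat S_j\in(m,m+1]$ and $\hat\omega_{j+1}$ active.

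We first treat the unconditioned walk. The symbols $\PP_x$ and $\E_x$ indicate that it starts at $x$.

\begin{lemma}\label{escape}
Let $K\geq0$ be an integer, $r,g\geq1$ and $x\leq m$. Let $\mathcal A_r$ be the event that level $m$ is hit at most $K$ times before $T(m+r)$. Then
\begin{align}
\PP_x(\mathcal A_r)&\leq\frac{C(K+1)}{r},&\PP_x(\mathcal A_r,\Delta(m)>g)&\leq\frac{C(K+1)}{rg^q},\label{e1}\\
\E_x[h(S_{T(2m)});\mathcal A_m]&\leq C(K+1),&\E_x[h(S_{T(2m)});\mathcal A_m,\Delta(m)>g]&\leq\frac{C(K+1)}{g^q}.\label{e2}
\end{align}
\end{lemma}

\begin{proof}
Put $\sigma_1:=0$. Let $\rho_i$ be the first time after $\sigma_i$ at which the walk exceeds $m$, and let $\sigma_{i+1}$ be the first time after $\rho_i$ at which it is at most $m$. Call the $i$th round a {\it success} if level $m$ is hit at time $\rho_i$. Call it an {\it escape} if the walk exceeds $m+r$ during $[\rho_i,\sigma_{i+1})$. Both events are determined by time $\sigma_{i+1}$.

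Given the past up to $\sigma_i$, a success has probability at least some constant $p_0>0$, by \eqref{unit}. Given the past up to $\rho_i$, an escape has probability at most $C(1+S_{\rho_i}-m)/r$, by \eqref{ruin}. So, by \eqref{over}, its probability given the past up to $\sigma_i$ is at most $C/r$.

Let $I_i$ be the event that the first $i-1$ rounds contain at most $K$ successes. At most $K+1$ successful rounds $i$ can satisfy $I_i$, whence $\sum_i\PP_x(I_i)\leq(K+1)/p_0$. On $\mathcal A_r$ there is an $i$ for which $I_i$ holds and the $i$th round is an escape. This proves the first bound in \eqref{e1}.

The event $\{\Delta(m)>g\}$ is determined by time $\rho_1$. On this event an escape in the first round contributes at most $Cr^{-1}\E_x[1+\Delta(m);\Delta(m)>g]$. The later rounds contribute at most $C(K+1)r^{-1}\PP_x\{\Delta(m)>g\}$. Now \eqref{over} gives the second bound.

Finally, $h(S_{T(2m)})\leq Cm+C(S_{T(2m)}-2m)$, and the conditional mean of $S_{T(2m)}-2m$ given the past up to $T(m)$ is at most $C+\Delta(m)$. Thus \eqref{e2} follows from \eqref{e1} with $r=m$ and \eqref{over}.
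\end{proof}

\begin{lemma}\label{levels}
Let $K\geq0$ be an integer and $g\geq1$.

\noindent (i) $\PP\{N_m\leq K\}\leq C(K+1)/m$ for all $m\in\N$.

\noindent (ii) $\PP\{N_m\leq K,\ \hat\Delta(m)>g\}\leq C(K+1)g^{-q/2}/m$ for all integers $m\geq g$.

\noindent (iii) If $0=m_0<m_1<\ldots<m_j$ are integers with $m_l-m_{l-1}\geq2g$ for all $l$, then
$$\PP\{N_{m_l}\leq K\text{ and }\hat\Delta(m_l)\leq g\text{ for }1\leq l\leq j\}\leq\prod_{l=1}^j\frac{C(K+1)}{m_l-m_{l-1}}.$$
\end{lemma}

\begin{proof}
We first bound the probability of the event $\mathcal J_m:=\{\hat S_{\hat T(m/2)}>m\}$. If $S_{T(m/2)}>m$, then $T(m/2)=L_{k+1}$ for some $k$ with $S_{L_k}\leq m/2<H_{k+1}$, and $h(S_{L_{k+1}})\leq CH_{k+1}$. Hence, by Lemma \ref{dual},
$$\PP(\mathcal J_m)\leq C\,\E[H;\,H>m/2]\sum_{k\geq0}\PP\{L_k<\tau,\ S_{L_k}\leq m\}.$$
The expectation is at most $Cm^{-1-q}$. The mean number of ladder heights in $(l,l+1]$ attained before $\tau$ is at most $C\PP\{T(l)<\tau\}\leq C/(l+1)$. So the sum is at most $C\log(m+1)$, and $\PP(\mathcal J_m)\leq Cm^{-1-q/2}$.

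Outside $\mathcal J_m$, apply Lemma \ref{dual} at time $T(2m)$ and the Markov property at the ladder epoch $T(m/2)$. This gives
$$\PP\{N_m\leq K,\ \mathcal J_m^c\}\leq\PP\{T(m/2)<\tau\}\sup_{x\leq m}\E_x[h(S_{T(2m)});\mathcal A_m].$$
The same inequality holds with the conditions $\hat\Delta(m)>g$ and $\Delta(m)>g$ inserted on the two sides. Parts (i) and (ii) now follow from \eqref{ruin} and \eqref{e2}.

For (iii), put $x_l:=(m_{l-1}+m_l)/2$ for $l\leq j$, and $x_{j+1}:=2m_j$. If $\hat\Delta(m_l)\leq g$, then the reversed walk exceeds $m_l-g\geq x_l$ before it exceeds $m_l$. So the event in (iii) implies, for each $l$, that $\hat S_{\hat T(x_l)}\leq m_l$ and that level $m_l$ is hit at most $K$ times during $[\hat T(x_l),\hat T(x_{l+1}))$. Apply Lemma \ref{dual} at time $T(x_{j+1})$, and then the Markov property at $T(x_j),\ldots,T(x_1)$. By \eqref{ruin}, \eqref{e1} and \eqref{e2}, the probability is at most
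$$\frac{C}{x_1}\cdot\prod_{l=1}^{j-1}\frac{C(K+1)}{x_{l+1}-m_l}\cdot C(K+1),$$
which is a bound of the required form.
\end{proof}

\subsection{Two independent environments}

Put $c:=(2\kappa\theta)^{-4}$ and $w_m:=e^{-cN_m}$. Lemma \ref{levels}(i) gives
\begin{equation}\label{w}
\E w_m\leq C/m,\qquad\E[w_m;\,N_m>K]\leq Ce^{-cK/2}/m.
\end{equation}
Let $\hat\omega'$ be an independent copy of $\hat\omega$. Objects constructed from it carry a prime.

\begin{prop}\label{overlap}
There are increasing events $G_1,G_2,\ldots$, determined by $\hat\omega$, such that $\lim_{r\to\infty}\PP(G_r)=1$ and, for all $A>0$ and $r\in\N$,
$$\sup_{n\in\N}\ \frac1n\,\E\Big[\exp\Big(A\sum_{m=1}^nw_mw_m'\Big);\,G_r\cap G_r'\Big]<\infty.$$
\end{prop}

\begin{proof}
For $i\in\N$, put
$$\lambda:=2^i,\qquad K:=\lceil i^{1/4}\rceil,\qquad g:=2^{\lfloor i/2\rfloor},$$
$$R:=\{m\in\N:\ 2g\leq m\leq e^\lambda,\ N_m\leq K,\ \hat\Delta(m)\leq g\}.$$
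We suppress the dependence on $i$ and take $i$ large whenever necessary. By Lemma \ref{levels}(iii) there is a constant $C_0$ such that
\begin{equation}\label{mp}
\PP\{m_1,\ldots,m_j\in R\}\leq\prod_{l=1}^j\frac{C_0K}{m_l-m_{l-1}}\quad\text{if }m_0=0\text{ and all }m_l-m_{l-1}\geq2g.
\end{equation}
For integers $u$ with $\lfloor i/2\rfloor\leq u\leq i$, let $M_u(m)$ be the number of points of $R$ in $(m,m+\exp(2^u)]$. Let $R^*$ be the set of those $m\in R$ for which $M_u(m)\leq i^{1/2}2^u$ for all such $u$. Put
$$\Sigma_i:=\sum_{m\leq e^\lambda,\ m\notin R^*}w_m.$$

\medskip
\noindent {\sc Step 1}. {\it The weight outside $R^*$ is small.} We bound $\E[M_u(m)^{16};m\in R]$ by summing over the tuples $m<m_1\leq\ldots\leq m_{16}\leq m+\exp(2^u)$. Select $m$. Then, going from left to right, select each point which lies at distance at least $2g$ from the last selected one. Apply \eqref{mp} to the selected points. An unselected point has at most $2g$ possible positions, and summing over the position of a selected point costs at most $C_0K(1+2^u)$. Since $g\leq2^u$,
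$$\E[M_u(m)^{16};\,m\in R]\leq16!\,\frac{C_0K}{m}\big(2g+C_0K(1+2^u)\big)^{16}\leq\frac{CK^{17}2^{16u}}{m}.$$
Markov's inequality and summation over $u$ give
$$\PP\{m\in R\setminus R^*\}\leq CiK^{17}i^{-8}/m\leq Ci^{-2}/m.$$
Together with \eqref{w} and Lemma \ref{levels}(ii), this yields
$$\E\Sigma_i\leq2g+C\lambda\big(e^{-cK/2}+Kg^{-q/2}+i^{-2}\big)\leq C\lambda i^{-2}.$$
Thus $\PP\{\Sigma_i>2^ii^{-1/2}\}\leq Ci^{-3/2}$. It follows that the events
$$G_r:=\{\Sigma_i\leq2^ii^{-1/2}\text{ for all }i\geq r\}$$
satisfy $\lim_{r\to\infty}\PP(G_r)=1$.

\medskip
\noindent {\sc Step 2}. {\it Large subsets of $R^*$ have many long gaps.} Fix $\hat\omega$, and let $B\subseteq R^*$ have $j\geq\lambda/i$ elements. Let $d_1,\ldots,d_{j-1}$ be the gaps between consecutive points of $B$. Call a gap {\it long} if $\log d_l\geq g/2$.

Let $\lfloor i/2\rfloor\leq u\leq2i/3$ and $p_u:=\lfloor i^{1/2}2^u\rfloor+1$. By the definition of $R^*$, any $p_u$ consecutive gaps add up to more than $\exp(2^u)$. So one of them is at least $\exp(2^u)/p_u\geq\exp(2^{u-1})$. Since $j\geq2p_u$,
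$$\#\{l:\log d_l\geq2^{u-1}\}\geq\Big\lfloor\frac{j-1}{p_u}\Big\rfloor\geq\frac{j}{8i^{1/2}2^u}.$$
All gaps counted here are long. There are at least $i/6$ admissible values of $u$, and for each $l$ the sum of $2^{u-2}$ over the $u$ with $2^{u-1}\leq\log d_l$ does not exceed $\log d_l$. Therefore
\begin{equation}\label{gaps}
\sum_{d_l\text{ long}}\log d_l\geq\sum_u2^{u-2}\,\frac{j}{8i^{1/2}2^u}\geq\frac{ji^{1/2}}{192}.
\end{equation}

\medskip
\noindent {\sc Step 3}. {\it The overlap of $R^*$ and $R'$.} A long gap satisfies $d_l\geq2g$ and $d_l^{1/2}\geq C_0K$. Apply \eqref{mp} for $R'$ to the right endpoints of the long gaps of $B$. By \eqref{gaps},
$$\PP\{B\subseteq R'\,|\,\hat\omega\}\leq\prod_{d_l\text{ long}}d_l^{-1/2}\leq\exp(-ji^{1/2}/384).$$
The condition with $u=i$ at the smallest point of $R^*$ shows that $\#R^*\leq2i^{1/2}\lambda$. Hence $R^*$ has at most $(2ei^{1/2}\lambda/j)^j\leq(6i^{3/2})^j$ subsets of size $j$. For large $i$, depending on $A$ but not on $\hat\omega$, we conclude that
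$$\PP\{\#(R^*\cap R')\geq j\,|\,\hat\omega\}\leq e^{-(A+1)j}\quad\text{for all }j\geq\lambda/i.$$
Thus $\E\exp(A\,\#(R^*\cap R'))\leq e^{A\lambda/i}+1$.

Since $w_m,w_m'\leq1$,
$$\sum_{m\leq e^\lambda}w_mw_m'\leq\Sigma_i+\Sigma_i'+\#(R^*\cap R').$$
For large $i\geq r$ we obtain
$$\E\Big[\exp\Big(A\sum_{m\leq e^\lambda}w_mw_m'\Big);\,G_r\cap G_r'\Big]\leq e^{2A\lambda i^{-1/2}}(e^{A\lambda/i}+1)\leq e^{\lambda/2}.$$
Every large $n$ belongs to $(e^{\lambda/2},e^\lambda]$ for some $i$, and the proposition follows.
\end{proof}

\subsection{Proof of absolute continuity}\label{sec:ac}

Let $\varphi(t):=\E[\exp(2\pi{\rm i}\langle t,Z\rangle)\,|\,\hat\omega]$ be the conditional characteristic function of $Z$, and put $D:=\lceil\theta\rceil^d$.

\begin{lemma}\label{fourier}
Almost surely, $\int_{\R^d}|\varphi(t)\varphi'(t)|{\rm d}t\leq\prod_{m\geq1}(1+Dw_mw_m')$.
\end{lemma}

\begin{proof}
Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer. Put
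$$F_m(t):=\exp\Big(-\sum_j\sum_{l=1}^d\big\|2\theta^{-\hat S_j}\langle t,\hat\zeta_{j+1,l}\rangle\big\|^2\Big),$$
where $j$ runs over the $N_m$ times at which the reversed walk hits level $m$. Average over the signs attached to these times, and use $|\cos\pi x|\leq\exp(-\|x\|^2)$. By \eqref{Z}, this gives $|\varphi|\leq F_1\cdots F_n$ for each $n$.

Put $\ell_m:=\theta^m/(4\kappa)$ and suppose that $\ell_{m-1}\leq|t-t^*|\leq\ell_m$. By \eqref{active}, for each hit $j$ of level $m$ there is an $l$ such that
$$\frac1{2\kappa^2\theta^2}\leq2\theta^{-\hat S_j}|\langle t-t^*,\hat\zeta_{j+1,l}\rangle|\leq\frac12.$$
Since $\|x\|^2+\|y\|^2\geq\|x-y\|^2/2$, it follows that $F_m(t)F_m(t^*)\leq w_m^2$. The same holds with primes.

Consider a cube of side $\ell_m$, all cubes being parallel to the axes. By the previous paragraph, the part of the cube on which $F_mF_m'>w_mw_m'$ has diameter at most $\ell_{m-1}$. So it lies in a single cube of side $\ell_{m-1}$. The rest is covered by $D$ cubes of side $\ell_{m-1}$. Let $Q_m$ be the supremum of the integrals of $\prod_{k\leq m}F_kF_k'$ over cubes of side $\ell_m$. We have shown that $Q_m\leq(1+Dw_mw_m')Q_{m-1}$. Also, $Q_0=\ell_0^d\leq1$. Letting $m\to\infty$ proves the lemma.
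\end{proof}

Put $W_n:=\prod_{m\leq n}(1+Dw_mw_m')$, so that $W_\infty=1+D\sum_{n\geq1}w_nw_n'W_{n-1}$. Fix $r\in\N$. We use H\"older's inequality, \eqref{w} and Proposition \ref{overlap} with $A=4D$ to obtain
$$\E[w_nw_n'W_{n-1};\,G_r\cap G_r']\leq(\E w_n)^{3/2}\big(\E[W_n^4;\,G_r\cap G_r']\big)^{1/4}=O(n^{-5/4}).$$
Hence $\E[W_\infty;G_r\cap G_r']<\infty$. By Lemma \ref{fourier},
$$\int_{\R^d}\big|\E[e^{2\pi{\rm i}\langle t,Z\rangle};\,G_r]\big|^2{\rm d}t\leq\E\Big[\int_{\R^d}|\varphi(t)\varphi'(t)|{\rm d}t;\,G_r\cap G_r'\Big]<\infty.$$
By Plancherel's theorem the measure $\PP\{Z\in\cdot,\ G_r\}$ has a square integrable density. These measures increase to $\rho$ as $r\to\infty$. Thus $\rho$ is absolutely continuous, and so is $\nu$ by \eqref{nu}.

\subsection{Proof of equivalence for $d=1$}

We return to the original pair $(\xi,\eta)$. Let $f$ be the density of $\nu$ and $E:=\{f>0\}$. Let $\Gamma$ be the set of increasing affine maps $\gamma$ such that $\gamma(E)\subseteq E$ up to a Lebesgue null set. This is a semigroup. It is closed in the group of increasing affine maps, because $\gamma\mapsto{\bf 1}_E\circ\gamma$ is continuous in $L^1_{\rm loc}$. Since $0=\nu(E^c)=\E\nu(\psi_1^{-1}(E^c))$, it contains the support of the distribution of $\psi_1$.

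So $\Gamma$ contains a map $\gamma_1$ with slope $a_1<1$ and fixed point $z$, say, and a map $\gamma_2$ with slope $a_2>1$. We may assume that the fixed point $y$ of $\gamma_2$ differs from $z$. Otherwise, choose by \eqref{A2} a map $\gamma\in\Gamma$ with $\gamma(z)\neq z$, and replace $\gamma_2$ with $\gamma\circ\gamma_2^k$ for a large $k$.

Let $k,m\to\infty$ in such a way that $a_1^ka_2^m\to1$. Then $\gamma_1^k\circ\gamma_2^m$ converges to the translation by $t:=z-y$, which therefore belongs to $\Gamma$. By symmetry, assume that $t>0$.

Choose an interval $I$ of length $t$ in which $E$ has a proportion $\varepsilon>0$ of the Lebesgue measure. Then $E$ has at least this proportion in each interval $\gamma_1^k(I+jt)$, $j,k\geq0$. For fixed $k$ these intervals have length $a_1^kt$, and they tile a half-line whose endpoint tends to $z$ as $k\to\infty$. Hence $E$ has proportion at least $\varepsilon$ in every bounded subinterval of $(z,\infty)$. By the Lebesgue density theorem, $E$ contains almost all of $(z,\infty)$.

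Let $J=(x_0,\infty)$, $x_0\geq-\infty$, be the largest interval of this form which is almost entirely contained in $E$. By maximality, $\gamma(J)\subseteq J$ for all $\gamma\in\Gamma$. So $Z$ lies in the closure of $J$ a.s., and this closure carries $\nu$ by \eqref{nu}. Thus $\nu$ is equivalent to Lebesgue measure on $J$. This finishes the proof of Theorem \ref{main1}.

\begin{proof}[Proof of Corollary \ref{cor}]
For $d=1$ and $\eta=1$, condition \eqref{A2} holds because $\xi$ is nondegenerate. By \eqref{Z}, the series in question is $Z$. Its distribution $\rho\leq\nu$ is absolutely continuous by Theorem \ref{main1}.
\end{proof}

\section{Proof of Theorem \ref{main2}}

Only singularity needs a proof. The distribution of $\psi_1$ has countable support, so the absolutely continuous and singular parts of $\nu$ are separately invariant. By uniqueness, one of them vanishes. It therefore suffices to show that $\rho$ is not absolutely continuous. We shall find runs of zeros in the binary expansion of $Z$ which are too long for a Lebesgue typical point.

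In this section $(S_n)$ is the walk with jumps distributed like $\upsilon$. We use the notation of Section \ref{sec:rev}, so that $Z=\sum_{j\geq0}2^{-\hat S_j}$. The walk descends by unit steps. Hence $U(\{y\})$ equals the same finite constant $c_0>0$ for all integers $y\geq0$. By \eqref{H}, $x^2\PP\{H>x\}$ is bounded away from $0$ and $\infty$ on $[1,\infty)$. In particular, ${\tt m}:=\E H<\infty$. Put
$$V_k:=\max_{j\leq L_k}\hat S_j-S_{L_k},\quad k\geq0.$$

\begin{lemma}\label{gap}
There is $\varepsilon\in(0,1/10]$ such that, with $n=n(g):=\lfloor e^{\varepsilon g}\rfloor$,
$$\liminf_{g\to\infty}\PP\{V_k\leq g\text{ and }H_{k+1}>2g\text{ for some }k<n\}>0,$$
where $g$ runs over the integers.
\end{lemma}

\begin{proof}
Reversing the order of the first $k$ blocks shows that $V_k$ has the same distribution as $-\min_{j\leq L_k}S_j$. Stop the walk at $L_k$ or on reaching $-g-1$, whichever comes first. The stopped martingale lies between $-g-1$ and the integrable variable $S_{L_k}$. Optional stopping gives
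$$g+1=\E\Big[S_{L_k}+g+1;\,\min_{j\leq L_k}S_j\geq-g\Big]\leq(2k{\tt m}+g+1)\PP\{V_k\leq g\}+\E(S_{L_k}-2k{\tt m})^+.$$
Truncate $H_1,\ldots,H_k$ at $k$ and use the inequality $(x-a)^+\leq x^2/a$ for $a>0$. This gives, for $k\geq1$ and a constant $C_1$,
$$\E(S_{L_k}-2k{\tt m})^+\leq k\E(H-k)^++{\tt m}^{-1}\E\min(H,k)^2\leq C_1\log(k+1).$$
Take $\varepsilon:=\min(1/(2C_1),1/10)$. Then $\PP\{V_k\leq g\}\geq c_1g/k$ for $g\leq k<n$ and a constant $c_1>0$.

Let $M$ be the number of $k<n$ with $V_k\leq g$ and $H_{k+1}>2g$. Since $V_k$ and $H_{k+1}$ are independent,
$$\E M\geq c_1g\,\PP\{H>2g\}\sum_{g\leq k<n}k^{-1},$$
and the right-hand side is bounded away from $0$ for large $g$.

We have $V_0=0$ and $V_{k+1}=\max(V_k-H_{k+1},D_{k+1})$, where $D_{k+1}\geq0$ depends only on the $(k+1)$st block. This recursion is monotone in $V_k$. So, after the first index counted by $M$, the conditional mean number of further indices is at most $\E M$. Hence $\E M\leq\PP\{M\geq1\}(1+\E M)$, which proves the lemma.
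\end{proof}

Put
$$\Theta_l:=\sum_{L_{l-1}<j\leq L_l}2^{S_{L_l}-\hat S_j}=\sum_{L_{l-1}\leq j<L_l}2^{S_j-S_{L_{l-1}}},\qquad\Theta_k^*:=\sum_{l>k}2^{k+1-l}\Theta_l.$$
By \eqref{U}, $\E\Theta_l=2c_0$ and so $\E\Theta_k^*=4c_0$. Thus, with probability tending to one as $g\to\infty$, we have $\max_{k<n}\Theta_k^*\leq n^2$ and $S_{L_n}+g\leq n^2$.

Suppose that these two bounds hold, and that $V_k\leq g$ and $H_{k+1}>2g$ for some $k<n$. Put $m:=S_{L_k}+g\leq n^2$. Then $2^m\sum_{j\leq L_k}2^{-\hat S_j}$ is an integer. Since all $H_l\geq1$,
$$2^m\sum_{j>L_k}2^{-\hat S_j}\leq2^{m-S_{L_{k+1}}}\Theta_k^*\leq2^{-g}n^2.$$
Hence $Z$ belongs to the $1$-periodic set
$$B_g:=\{z\in\R:\ \|2^mz\|\leq2^{-g}n^2\text{ for some integer }m\in[0,n^2]\}.$$
By Lemma \ref{gap}, $\liminf_{g\to\infty}\rho(B_g)>0$. On the other hand, the Lebesgue measure of $B_g\cap[0,1]$ is at most $4n^42^{-g}$, which tends to $0$ because $4\varepsilon<\log2$. So $\rho$ is not absolutely continuous, and Theorem \ref{main2} is proved.

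\section{Proof of Theorem \ref{main3}}

For $b\in(0,1]$ put $P_b\phi(x):=\E\phi(be^{-\xi}x+\eta)$. For $b<1$ the series $Y_b$ converges a.s.\ by \eqref{A1}, and its distribution $\pi_b$ satisfies $\pi_bP_b=\pi_b$.

Fix a continuous compactly supported function $\phi\geq0$ with $\E\phi(Z)>0$. For each starting point $x$, the variables $X_{L_k}=\Psi_k\circ\ldots\circ\Psi_1(x)$ converge in distribution to $Z$. Hence
\begin{equation}\label{rec}
\sum_{k\geq0}P_1^k\phi(x)=\infty,\quad x\in\R^d.
\end{equation}
The functions $(b,x)\mapsto P_b^k\phi(x)$ are continuous. So for every compact set $B$ there is $N\in\N$ such that $\sum_{k<N}P_b^k\phi\geq1$ on $B$ for all $b$ close to $1$. Integrating with respect to $\pi_b$ gives
\begin{equation}\label{harnack}
\pi_b(B)\leq N\int\phi\,{\rm d}\pi_b.
\end{equation}

Let $(x,y)$ be a point of the support of $(\xi,\eta)$ with $x>0$. The support of $\pi_b$ is closed and invariant under $z\mapsto be^{-x}z+y$. It therefore contains the fixed point $y/(1-be^{-x})$, which is bounded in $b$. Together with \eqref{harnack} this shows that $\int\phi\,{\rm d}\pi_b>0$ for $b$ close to $1$. It also shows that the measures $\pi_b/\int\phi\,{\rm d}\pi_b$ are bounded on each compact set as $b\to1-$.

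Let $\pi$ be a vague limit point of these measures, so that $\int\phi\,{\rm d}\pi=1$. For continuous compactly supported $\phi_1\geq0$ and $\phi_2$ with values in $[0,1]$, we have $\int\phi_2P_b\phi_1\,{\rm d}\pi_b\leq\int\phi_1\,{\rm d}\pi_b$. Also, $P_b\phi_1\to P_1\phi_1$ locally uniformly. Passing to the limit and then letting $\phi_2\uparrow1$, we obtain $\pi P_1\leq\pi$. The nonnegative measure $\pi-\pi P_1$ satisfies
$$\int\sum_{k<n}P_1^k\phi\ {\rm d}(\pi-\pi P_1)\leq\int\phi\,{\rm d}\pi=1,\quad n\in\N,$$
so it vanishes by \eqref{rec}. Thus $\pi$ is invariant, and $\pi=\nu/\int\phi\,{\rm d}\nu$ by Proposition \ref{bbe}.

We have proved that $\pi_b/\int\phi\,{\rm d}\pi_b$ converges vaguely to $\nu/\int\phi\,{\rm d}\nu$ as $b\to1-$. By Theorem \ref{main1}, the boundaries of $B_1$ and $B_2$ are $\nu$-null, and the claim follows.

\end{document}
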